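\documentclass{amsart}
\usepackage{amssymb}
\usepackage[headings]{fullpage}
\usepackage[colorlinks]{hyperref}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\Qq}{\QQ_{p^2}}
\newcommand{\Qrc}{\QQ_{p^2}^{\mathrm{rc}}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bH}{\mathbf H}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bK}{\mathbf K}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bY}{\mathbf Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Fil}{Fil}
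\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Mordell--Weil ranks over $p$-adic Lie extensions at supersingular primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be a principally polarised abelian variety over $\QQ$ of dimension $h\ge2$, and let $p\ge5$ be a good prime at which $B$ has Frobenius polynomial $(X^2+p)^h$ and surjective mod $p$ representation. We show that the rank of $B$ over the field of definition of its $p^n$-isogenies is $o$ of the degree of this field, and that the $p$-rank of the Tate--Shafarevich group is at least a constant times the degree. The same holds over these fields for every elliptic curve over $\QQ$ which is supersingular at $p$. Nothing is assumed about Selmer groups, $\mu$-invariants or Tate--Shafarevich groups. We deduce this from a general theorem on $p$-adic Lie extensions, whose proof combines $p$-adic transcendence with signed Selmer groups in which the sign varies with the prime.
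\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be an abelian variety over $\QQ$, let $p$ be an odd prime, and let $L$ be a finitely ramified $p$-adic Lie extension of $\QQ$ with Galois group $G$ and layers $L_n$. Descent gives $\rank A(L_n)=O([L_n:\QQ])$. Harris \cite{harris} showed that this bound improves by a factor $p^n$ when the Selmer group over $L$ is cotorsion. For ordinary elliptic curves and extensions containing the cyclotomic tower, cotorsion is part of the $\mathfrak M_H(G)$-conjecture of \cite{cfksv}. When $G$ is insoluble, it is known under hypotheses such as the vanishing of a $\mu$-invariant \cite{ch}.

At a supersingular prime the Selmer group is not cotorsion. Kobayashi \cite{kobayashi} repaired this over $\QQ(\mu_{p^\infty})$ with his signed Selmer groups, and Lei and Zerbes \cite{lz} proposed signed Selmer groups and an $\mathfrak M_H(G)$-conjecture over $p$-adic Lie extensions. The signed theory has since been developed over $\Zp^2$-extensions \cite{kim,kms}, where it gives bounds for ranks \cite{ls}; see also \cite{hl}. However, we know of no published improvement of the descent bound in an insoluble tower at a supersingular prime. In this paper we obtain one, unconditionally.

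Let $p\ge5$, and let $B$ be a principally polarised abelian variety over $\QQ$ of dimension $h\ge2$. Suppose that $B$ has good reduction at $p$ with Frobenius polynomial $(X^2+p)^h$, which is the analogue of the condition $a_p=0$, and that $\Gal(\QQ(B[p])/\QQ)=\mathrm{GSp}_{2h}(\FF_p)$. Let $K_n$ be the smallest field over which all subgroups of $B[p^n]$ are defined, so that $\Gal(K_n/\QQ)=\mathrm{PGSp}_{2h}(\ZZ/p^n)$. We prove in Theorems~\ref{isogeny} and~\ref{sha} that
\[
 \lim_{n\to\infty}\frac{\rank A(K_n)}{[K_n:\QQ]}=0
 \qquad\text{and}\qquad
 \liminf_{n\to\infty}\frac{\dim_{\FF_p}\Sha(A/K_n)[p]}{[K_n:\QQ]}>0
\]
for $A=B$, for every elliptic curve $A$ over $\QQ$ with good supersingular reduction at $p$, and more generally for every $A$ satisfying Assumption~\ref{assA}. In particular, for every number field $F$ in which $p$ splits completely, both statements hold over $FK_n$ for every elliptic curve over $F$ which has good reduction above $p$ and is supersingular at one of these primes.

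The main idea is that in a non-commutative tower no single choice of sign describes the rational points. As in the orbit method \cite{howe}, a representation of $\Gal(L_n/\QQ)$ has an approximate parameter $\xi$ in the dual $\fg^*$ of the Lie algebra of $G$. Suppose that the decomposition group at a prime $w\mid p$ of $L$ is one-dimensional, with Lie algebra spanned by $X_w$. The conductor of the representation at $w$ is then governed by the valuation of $\xi(X_w)$, and the correct sign at $w$ is
\[
 s_\xi(w)=(-1)^{\,n-v_p(\xi(X_w))}.
\]
If $w\mapsto\xi(X_w)$ has a zero, the sign oscillates near it. Translating by an element of $G$ close to $1$ then changes the signs at a small proportion of the primes, and by symmetry it does not change the rank of the signed Selmer group. On the other hand, if there were many rational points with parameter $\xi$, transcendence would force them to span almost all local points at any small set of primes. By reciprocity, changing the signs on such a set would lower the rank. This contradiction proves Theorem~\ref{main}: the Mordell--Weil group has density zero on the cone of all $\xi$ which annihilate some $X_w$.

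In Section~\ref{signed} we define the signed Selmer groups. The local input is due to Kobayashi for the cyclotomic tower. For the ring class tower of $\Qq$ it is the sign decomposition of Burungale, Kobayashi, Nakamura and Ota \cite{bkno}, which extends \cite{rubin,bko}. Choosing the sign at each prime by the parity of the conductor is familiar from the commutative case \cite{kim,ls}.

In Section~\ref{logs} we prove the statement on local points. The transcendence theorem used there is essentially due to Waldschmidt \cite{wald83,wald11}; we include a proof of the form we need. For a different recent use of transcendence for $p$-adic logarithms of rational points, see \cite{bsw}. Section~\ref{ranks} contains the translation argument, which is the new step. In Section~\ref{towers} we show that the cone is all of $\fg^*$ for the fields $K_n$.

We do not prove the $\mathfrak M_H(G)$-conjecture. For extensions containing the cyclotomic tower, and for $h=1$, the method treats only part of the Mordell--Weil group. These limitations are explained in Section~\ref{difficulties}.

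\section{Notation and background}

Let $p$ be an odd prime. Let $L$ be a Galois extension of $\QQ$, unramified outside a finite set of primes, whose Galois group $G$ is a $p$-adic Lie group of dimension $d$. Fix an open normal uniform subgroup $G_0$ of $G$, and let $\fg$ be its Lie algebra over $\Zp$, so that $[\fg,\fg]\subset p\fg$. Put
\[
 G_n=\exp(p^n\fg),\qquad L_n=L^{G_n},\qquad \ell_n=[L_n:\QQ],\qquad \fg^*=\Hom(\fg,\Zp).
\]
A dimension depending on $n$ is called \emph{negligible} if it is $o(\ell_n)$. For a closed subgroup $G'$ of $G$ we write $\Lambda(G')=\Zp[[G']]\otimes\Qp$.

Let $\Omega$ be the compact space of primes of $L$ above $p$, and let $\nu$ be its $G$-invariant probability measure. Write $D_w$ for the decomposition group of $w\in\Omega$ and $L_w=\bigcup_nL_{n,w}$. Let $\Qq$ be the unramified quadratic extension of $\Qp$. Its \emph{ring class tower} $\Qrc$ is the abelian extension of $\Qq$ with Galois group $C=\Qq^\times/\Qp^\times$.

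\subsection{The assumptions}

\begin{assumption}\label{assL}\
\begin{enumerate}
\item The field $L_w$ is an infinite extension of $\Qp$ contained in $\Qp(\mu_{p^\infty})$ or in $\Qrc$.
\item No non-trivial extension of $\QQ$ inside $L$ is unramified at $p$.
\item No open subgroup of $G$ has a non-trivial finite normal subgroup.
\end{enumerate}
\end{assumption}

By (1), the group $\Gamma_w=D_w\cap G_0$ is isomorphic to $\Zp$ and lies in the inertia group. Let $\gamma_w$ be a topological generator and $X_w=\log\gamma_w\in\fg$. The element $X_w$ is well defined up to $\Zp^\times$, and $X_{\sigma w}=\Ad(\sigma)X_w$ up to $\Zp^\times$.

\begin{assumption}\label{assA}
The abelian variety $A\ne0$ over $\QQ$ has good reduction at $p$. The Frobenius polynomial at $p$ of each $\QQ$-simple factor of $A$ has the form $(X^2+p)^aQ(X)$, where $a\ge1$ and all roots of $Q$ have $p$-adic valuation $0$ or $1$.
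\end{assumption}

From now until Theorem~\ref{main}, both assumptions are in force and $A$ is simple over $\QQ$, of dimension $g$. Let $\cD=\End_\QQ(A)\otimes\QQ$, let $Z$ be the centre of $\cD$, and put $T=T_pA$, $V=T\otimes\Qp$ and $P_n=A(L_n)\otimes\QQ$. Since $A$ has good reduction at $p$, its geometric endomorphisms are defined over a field unramified at $p$. Hence Assumption~\ref{assL}(2) gives
\begin{equation}\label{endos}
 \End_{L_n}(A)\otimes\QQ=\cD\qquad\text{for all }n.
\end{equation}

\subsection{Ranks of Iwasawa modules}

Let $G'$ be open in $G$ and let $\bY$ be a finitely generated $\Lambda(G')$-module. Define
\[
 r(\bY)=\frac{\rank_{\Lambda(G_m)}\bY}{[G:G_m]}
\]
for any $m$ with $G_m\subset G'$. This is independent of $m$ and additive in exact sequences. By a theorem of Harris (\cite[Theorem~1.10]{harris}; see also \cite[Theorem~2.1]{blls}),
\begin{equation}\label{harris}
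 \dim_{\Qp}\bY_{G_n}=r(\bY)\ell_n+o(\ell_n),\qquad \dim_{\Qp}H_i(G_n,\bY)=o(\ell_n)\quad(i\ge1).
\end{equation}
The second estimate follows from the first by dimension shifting.

For an idempotent $e\in Z[G'/G_n]$, let $\tr(e)$ be the coefficient of the identity in $e$. Then $\dim_Z eZ[G'/G_n]=\tr(e)[G':G_n]$, so $\tr(e)$ is a rational number in $[0,1]$.

\begin{lemma}\label{regular}
Let $\bY$ be a finitely generated $Z\otimes_\QQ\Lambda(G')$-module. Then
\[
 \dim_{\Qp}e\bY_{G_n}=r(\bY)\tr(e)\ell_n+o(\ell_n),
\]
uniformly in the idempotent $e\in Z[G'/G_n]$.
\end{lemma}

\begin{proof}
We may assume that $\bY$ is a module over $R=Z_{\mathfrak p}\otimes_{\Qp}\Lambda(G')$ for a prime $\mathfrak p\mid p$ of $Z$. For a finite field $k$ of characteristic $p$, the ring $k[[G']]$ is prime if and only if $G'$ has no non-trivial finite normal subgroup \cite[Theorem~A]{ab}. By Assumption~\ref{assL}(3), it follows that the Noetherian ring $R$ is prime. By Goldie's theorem, its ring of fractions is simple Artinian, so some power $\bY^i$ with $i\ge1$ becomes free over that ring. This gives an exact sequence
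\[
 0\to R^j\to\bY^i\to\bY'\to0
\]
in which each element of $\bY'$ is killed by a non-zero-divisor $x\in R$. As $r(R/Rx)=0$, we have $r(\bY')=0$. The asserted formula is exact for $R^j$, and by \eqref{harris} the map $(R^j)_{G_n}\to(\bY^i)_{G_n}$ has kernel and cokernel of negligible dimension.
\end{proof}

\subsection{Iwasawa cohomology}

Let $S$ be a finite set of places containing $p$, $\infty$, the primes ramified in $L$ and the bad primes of $A$. Let $G_S(L_n)$ be the Galois group of the maximal extension of $L_n$ unramified outside $S$. Put
\[
 H_n=H^1(G_S(L_n),V),\qquad N_n=\bigoplus_{u\mid p}H^1(L_{n,u},V),\qquad W_n=\bigoplus_{u\mid p}H^1_f(L_{n,u},V),
\]
and let $M_n$ be the image of $H_n$ in $N_n$. The Kummer map embeds $P_n\otimes\Qp$ in $H_n$, and its image in $N_n$ lies in $M_n\cap W_n$. The logarithm identifies $W_n$ with $\Lie A\otimes_\QQ L_n\otimes_\QQ\Qp$.

A polarisation of $A$ and local duality give a perfect $G$-invariant pairing on $N_n$, for which $W_n$ is its own annihilator. Since $H^1(L_{n,u},V)=0$ for $u\nmid p$, global reciprocity shows that $M_n$ is isotropic.

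Define $\bH=\Qp\otimes\varprojlim H^1(G_S(L_n),T)$ and $\bN=\Qp\otimes\varprojlim\bigoplus_{u\mid p}H^1(L_{n,u},T)$, and let $\bM$ be the image of $\bH$ in $\bN$. Iwasawa cohomology is computed by perfect complexes whose derived $G_n$-coinvariants compute cohomology over $L_n$ \cite[Proposition~1.6.5]{fk}. So these modules are finitely generated. By \eqref{harris} and the descent spectral sequence, the maps
\begin{equation}\label{descent}
 \bH_{G_n}\to H_n\qquad\text{and}\qquad\bN_{G_n}\to N_n
\end{equation}
have kernels and cokernels of negligible dimension. For a submodule $\bY$ of $\bN$, write $\bY[n]$ for its image in $N_n$.

\begin{lemma}\label{images}
Let $\bY,\bY'$ be $Z\otimes\Lambda(G')$-submodules of $\bN$.
\begin{enumerate}
\item We have $\dim e\bY[n]=r(\bY)\tr(e)\ell_n+o(\ell_n)$, uniformly in the idempotent $e\in Z[G'/G_n]$.
\item The inclusions $\bN[n]\subset N_n$, $\bM[n]\subset M_n$ and $(\bY\cap\bY')[n]\subset\bY[n]\cap\bY'[n]$ have negligible codimension.
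\end{enumerate}
\end{lemma}

\begin{proof}
The kernel of $\bY_{G_n}\to\bN_{G_n}$ is a quotient of $H_1(G_n,\bN/\bY)$. So (1) follows from \eqref{harris}, \eqref{descent} and Lemma~\ref{regular}. The first two assertions of (2) follow from \eqref{descent}. For the third, apply (1) with $e=1$ to $\bY$, $\bY'$, $\bY+\bY'$ and $\bY\cap\bY'$, and use the additivity of $r$.
\end{proof}

If $U\subset\Omega$ is open and closed, then it is $G_n$-stable for large $n$. We write $N_{n,U}$, $W_{n,U}$ and $\bN_U$ for the direct summands belonging to the primes in $U$, and $\pi_U$ for the projection onto them. If $U$ is stable under $G'\supset G_n$, the normal basis theorem shows that $W_{n,U}$ is free over $(Z\otimes\Qp)[G'/G_n]$. Therefore
\begin{equation}\label{dimW}
 \dim eW_{n,U}=g\,\nu(U)\tr(e)\ell_n
\end{equation}
for every idempotent $e\in Z[G'/G_n]$.

\subsection{Parameters of representations}\label{parameters}

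Fix a compatible system of primitive $p^m$-th roots of unity $\zeta_{p^m}$. For $n\ge2m$, the map $Y\mapsto\exp(p^{n-m}Y)$ is a $G$-equivariant isomorphism of groups $\fg/p^m\fg\cong G_{n-m}/G_n$. So each $\xi\in\fg^*/p^m\fg^*$ defines a character
\[
 \chi_\xi:G_{n-m}/G_n\to\mu_{p^m},\qquad \exp(p^{n-m}Y)\mapsto\zeta_{p^m}^{\xi(Y)}.
\]

Call a subset $\cU$ of $\fg^*$ a \emph{sector} if it is compact, open and stable under $\Zp^\times$. It is then a union of classes modulo $p^m$ for some $m$. For $n\ge2m$, let $e_n(\cU)\in\QQ[G_{n-m}/G_n]$ be the sum of the idempotents of the characters $\chi_\xi$ with $\xi\in\cU/p^m\fg^*$. This element does not depend on $m$ and is additive in $\cU$. Moreover $\tr e_n(\cU)=\vol(\cU)$, where $\vol$ is the Haar measure on $\fg^*$ of total mass one.

\begin{definition}
For $\xi\in\fg^*$ and $w\in\Omega$, put $v_\xi(w)=v_p(\xi(X_w))$. The \emph{cone} of $L$ is
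\[
 \cC=\{\xi\in\fg^*:\xi(X_w)=0\text{ for some }w\in\Omega\}.
\]
\end{definition}

\section{The signed Selmer groups}\label{signed}

\subsection{The local conditions}

Fix $w\in\Omega$. For a crystalline representation $V'$ of $\Gal(\overline{\QQ}_p/\Qp)$ with lattice $T'$, put $\bN_w(V')=\Qp\otimes\varprojlim H^1(L_{n,w},T')$. If $Y$ is a representation of a finite quotient of $D_w$ and $k\ge1$, let $Y^{(k)}$ be the direct summand on which the eigenvalues of $\gamma_w$ have order $p^k$. It is the kernel of $\Phi_{p^k}(\gamma_w)$, where $\Phi_{p^k}$ is the cyclotomic polynomial.

\begin{definition}
Let $\bN_w^\pm(V')$ be the set of $x\in\bN_w(V')$ whose image in $H^1(L_{n,w},V')^{(k)}$ lies in $H^1_f(L_{n,w},V')$ for all $n$ and all $k\ge1$ with $(-1)^k=\pm1$.
\end{definition}

These are $\Lambda(D_w)$-submodules, and they are functorial in $V'$. For a $\Lambda(D_w)$-module $\bY$, put $r_w(\bY)=\rank_{\Lambda(\Gamma_w)}\bY/[D_w:\Gamma_w]$. Recall that $r_w(\bN_w(V'))=\dim V'$, and that the functor $\bN_w$ is exact up to modules of rank zero.

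Let $V_0$ be the rational Tate module of an elliptic curve $E_0$ over $\Qp$ with good reduction and $a_p=0$. Over $\Qq$, it is a one-dimensional $\Qq$-vector space on which the Galois group acts by the Lubin--Tate character $\psi$ of the uniformiser $-p$.

\begin{lemma}\label{rank2}
We have $r_w\big(\bN_w^+(V_0)+\bN_w^-(V_0)\big)=2$.
\end{lemma}

\begin{proof}
The field $L_w$ is the fixed field, in $\Qp(\mu_{p^\infty})$ or $\Qrc$, of a finite group of order prime to $p$. On taking invariants, we may assume that it is the whole tower. A character which takes a value of order $p^k>1$ at $\gamma_w$ then has conductor exponent $k+k_0$, for a constant $k_0$.

Suppose that $L_w=\Qp(\mu_{p^\infty})$. Kobayashi \cite[\S8]{kobayashi} constructs two Coleman maps $\bN_w(V_0)\to\Lambda(D_w)$, whose kernels annihilate his groups $\hat E_0^+$ and $\hat E_0^-$ respectively. After tensoring with $\Qp$, one of these groups contains the components of the local points at all wild characters of even conductor exponent, and the other contains those of odd exponent. Hence both modules $\bN^\pm_w(V_0)$ have rank at least one. If $x$ lies in both, then a multiple of $(\gamma_w-1)x$ by a power of $p$ is a norm-compatible system of points of $\hat E_0$. Such a system is zero, since $\hat E_0$ has height two \cite{cg}. So the intersection has rank zero.

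Suppose that $L_w=\Qrc$. Let $\cO$ be the ring of integers of $\Qq$, and let $\mathbb T$ be the representation of rank two over $\cO[[C]]$ induced from the product of $\psi$ and the inverse tautological character. By Shapiro's lemma, $\bN_w(V_0)=H^1(\Qp,\mathbb T)\otimes\Qp$. The tautological character is trivial on $\Qp^\times$, so $\det\mathbb T=\det V_0$ is the cyclotomic character. Thus $\mathbb T$ is symplectic self-dual. Its residual representations have no invariants, because inertia acts on them through powers of a fundamental character of level two with exponents $\equiv1\pmod{p-1}$.

For such a representation, the main theorem of \cite{bkno} gives a decomposition $H^1(\Qp,\mathbb T)=H_+\oplus H_-$ into free modules of rank one, with the following property. At each de Rham specialisation, $H^1_f$ is the specialisation of $H_{-\hat\varepsilon}$, where $\hat\varepsilon$ is the root number multiplied by a sign depending only on the Hodge--Tate weights.

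At a character $\theta$ of $C$ of finite order and conductor exponent $f$, the unitarily normalised Weil--Deligne representation is induced from $\eta\theta$, with $\eta$ the unramified quadratic character of $\Qq^\times$. Let $\Delta\in\Zp^\times$ be a non-square. The root number of $\theta$ is $\theta(\sqrt\Delta)$ by the theorem of Fr\"ohlich and Queyrut \cite{fq}. So $\hat\varepsilon$ is $(-1)^f\theta(\sqrt\Delta)$ up to a constant sign. The element $\sqrt\Delta$ has order two in $C$, so $\theta(\sqrt\Delta)$ is constant on each local factor of $\cO[[C]]$. On each such factor, one of $H_\pm$ is therefore contained in $\bN_w^+(V_0)$ and the other in $\bN_w^-(V_0)$.
\end{proof}

\begin{proposition}\label{local}
We have $r_w(\bN_w^\pm(V))=g$ and $r_w\big(\bN_w^+(V)+\bN_w^-(V)\big)\ge g+a$.
\end{proposition}

\begin{proof}
Let $V'$ be crystalline and $k\ge1$. Inertia acts trivially on the crystalline Dieudonn\'e modules of $V'$ and $V'^*(1)$ over $L_{n,w}$. Hence $H^0(L_{n,w},V')^{(k)}$ and $H^2(L_{n,w},V')^{(k)}$ vanish, and the exponential map of \cite{bk} is an isomorphism
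\[
 \big(L_{n,w}\otimes\mathbb D_{\mathrm{dR}}(V')/\Fil^0\big)^{(k)}\cong H^1_f(L_{n,w},V')^{(k)}.
\]
So $H^1(L_{n,w},-)^{(k)}$ and $H^1_f(L_{n,w},-)^{(k)}$ are exact on crystalline representations. For all but finitely many $k$, the module $\bN_w^\pm(V')/\Phi_{p^k}(\gamma_w)$ injects into $\bN_w(V')/\Phi_{p^k}(\gamma_w)$, and hence into $H^1(L_{n,w},V')^{(k)}$ for $n$ large. Taking $k$ of the appropriate parity, we obtain
\begin{equation}\label{upper}
 r_w(\bN_w^\pm(V'))\le\dim\mathbb D_{\mathrm{dR}}(V')/\Fil^0.
\end{equation}
With Lemma~\ref{rank2}, this gives $r_w(\bN_w^\pm(V_0))=1$.

Let $V^{\mathrm m}\subset V^\circ\subset V$ correspond to the multiplicative and the connected parts of $A[p^\infty]$ over $\Zp$, so $\dim V^{\mathrm m}=g-a$. The Frobenius endomorphism of the reduction of $A$ is semisimple, so $\varphi^2=-1/p$ on $\mathbb D_{\mathrm{cris}}(V^\circ/V^{\mathrm m})$. The subspace $\Fil^0\cap\varphi\Fil^0$ of this module is $\varphi$-stable, hence zero by weak admissibility. A basis of $\Fil^0$ therefore gives an isomorphism $V^\circ/V^{\mathrm m}\cong V_0^a$.

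For $V^{\mathrm m}$ we have $(H^1_f)^{(k)}=(H^1)^{(k)}$. By exactness, the preimage of $\bN_w^\pm(V_0^a)$ in $\bN_w(V^\circ)$ maps into $\bN_w^\pm(V)$. Each of these two preimages has rank $(g-a)+a$, and their sum has rank $(g-a)+2a$. Together with \eqref{upper}, this proves the proposition.
\end{proof}

\subsection{Signs which vary with the prime}

We have $\bN=\Lambda(G)\otimes_{\Lambda(D_w)}\bN_w(V)$. Induction is exact, so we may define submodules $\bN^\pm=\Lambda(G)\otimes_{\Lambda(D_w)}\bN_w^\pm(V)$ of $\bN$. They are stable under $Z$ and under all the projections $\pi_U$, and their elements satisfy the defining condition of $\bN^\pm_{w'}(V)$ at every $w'\in\Omega$. Put $\bN^\pm_U=\pi_U\bN^\pm$. Induction carries $r_w$ to $r$, and $G$ permutes the $G_m$-orbits on $\Omega$ transitively. So Proposition~\ref{local} gives
\begin{equation}\label{signedranks}
 r(\bN_U)=2g\,\nu(U),\qquad r(\bN_U^\pm)=g\,\nu(U),\qquad r(\bN_U^++\bN_U^-)\ge(g+a)\nu(U).
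\end{equation}

\begin{definition}
Let $s:\Omega\to\{+1,-1,0\}$ be locally constant. Put
\[
 \bN^s=\bN^+_{s^{-1}(1)}\oplus\bN^-_{s^{-1}(-1)}\oplus\bN_{s^{-1}(0)}.
\]
The compact signed Selmer group $\Sel^s(A/L)$ is the preimage of $\bN^s$ in $\bH$. We write $\bK^s=\bM\cap\bN^s$ for its image in $\bN$, and $\bN^s_U=\pi_U\bN^s$.
\end{definition}

These are modules over $Z\otimes\Lambda(G')$ for any open subgroup $G'$ fixing $s$. For $\sigma\in G$ we have $\sigma\bN^s=\bN^{\sigma s}$ and $\sigma\bK^s=\bK^{\sigma s}$, where $(\sigma s)(w)=s(\sigma^{-1}w)$.

Given $\xi\in\fg^*$, $m\ge1$ and $\delta\in\{\pm1\}$, define
\begin{equation}\label{pattern}
 s(w)=\begin{cases}\delta\,(-1)^{v_\xi(w)}&\text{if }v_\xi(w)<m,\\ 0&\text{otherwise,}\end{cases}
 \qquad\qquad e_n=e_n(\Zp^\times\xi+p^m\fg^*).
\end{equation}
Let $G_{\xi,m}\supset G_m$ be the stabiliser of $\xi$ modulo $p^m$. It fixes $\min(v_\xi,m)$, and hence $s$.

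\begin{lemma}\label{match}
Let $s$ and $e_n$ be as in \eqref{pattern}, and let $n\ge2m$ run over the integers with $(-1)^n=\delta$.
\begin{enumerate}
\item If $U$ is $G_m$-stable and $v_\xi<m$ on $U$, then $e_n\bN_U^s[n]\subset e_nW_{n,U}$.
\item The subspace $\bN^s[n]\cap e_nW_n$ has negligible codimension in $e_nW_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in e_n\bN_U^s[n]\subset\bN^s_U[n]$, let $w\in U$, and put $v=v_\xi(w)$. Each character occurring in $e_n$ takes a value of order $p^{m-v}>1$ at $\gamma_w^{p^{n-m}}$. So $x$ is killed by $\Phi_{p^{m-v}}(\gamma_w^{p^{n-m}})=\Phi_{p^{n-v}}(\gamma_w)$. As $\gamma_w$ fixes $w$, the component of $x$ at $w$ lies in $H^1(L_{n,w},V)^{(n-v)}$. Since $(-1)^{n-v}=s(w)$, it lies in $H^1_f$. This proves (1).

The inclusion in (1) has negligible codimension, by Lemma~\ref{images}(1), \eqref{dimW} and \eqref{signedranks}. On the set $s^{-1}(0)$ no condition is imposed, and Lemma~\ref{images}(2) applies. This proves (2).
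\end{proof}

\section{Logarithms of rational points}\label{logs}

The aim of this section is Proposition~\ref{surject}, which says that a large group of rational points spans almost all local points at a small set of primes.

\subsection{A transcendence theorem}

The following is Waldschmidt's bound; compare \cite{wald83} and, for simple abelian varieties, \cite{wald11}. We prove it with Laurent's interpolation determinants \cite{laurent}.

\begin{theorem}\label{trans}
Let $\cA$ be an abelian variety of dimension $q\ge1$ over a number field $k\subset\Cp$, let $\Pi$ be a subgroup of $\cA(k)$, and let $\mu>0$. Suppose that the image of $\Pi$ in every quotient $\cA'$ of $\cA$ defined over $k$ has rank at least $\mu\dim\cA'$. Then the $\Cp$-span of $\log\Pi$ in $\Lie\cA\otimes_k\Cp$ has dimension $\rho\ge\mu q/(\mu+2)$.
\end{theorem}

\begin{proof}
We first show that the hypothesis holds for all quotients over $\overline k$. For an abelian subvariety $\mathcal B$ of $\cA_{\overline k}$, put $f(\mathcal B)=\rank(\Pi\cap\mathcal B)-\mu\dim\mathcal B$. Then
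\[
 f(\mathcal B+\mathcal B')+f\big((\mathcal B\cap\mathcal B')^\circ\big)\ge f(\mathcal B)+f(\mathcal B').
\]
So there is a largest $\mathcal B_0$ at which $f$ attains its maximum. It is Galois-stable, hence defined over $k$, and the hypothesis gives $f(\mathcal B_0)\le f(\cA)$. Thus $f(\mathcal B)\le f(\cA)$ for all $\mathcal B$, as required.

Embed $\cA$ in a projective space over $k$, with the origin in the chart $X_0\ne0$. Note that $\rho\ge1$, since $\Pi$ is infinite. Choose linear coordinates $z=(z_1,\dots,z_\rho)$ on the span of $\log\Pi$ such that $\exp$ converges on the closed unit polydisc and the functions $(X_i/X_0)\circ\exp$ are given there by power series. Their coefficients are bounded by some $c_0\ge1$. Replacing $\Pi$ by a subgroup of finite index, we may assume that it is free with basis $x_1,\dots,x_l$, and that each of its elements is $\exp(z)$ with $|z_i|_p\le1/p$ for all $i$.

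We use the zero estimate \cite[Th\'eor\`eme~2.1]{philippon}. It gives a constant $c_1\ge1$ with the following property. Let $\Sigma\subset\cA(\overline k)$ be a finite set containing $0$. If a form of degree $\delta$ vanishes on the $q$-fold sum $\Sigma+\dots+\Sigma$ but not on $\cA$, then there is an abelian subvariety $\mathcal B\ne\cA$ such that the image of $\Sigma$ in $\cA/\mathcal B$ has at most $c_1\delta^{\dim\cA/\mathcal B}$ elements.

Let $\delta$ be large, put $t=\lceil(c_1\delta)^{1/\mu}\rceil$, and take $\Sigma=\{\sum t_ix_i:0\le t_i\le t\}$. The image of $\Sigma$ in $\cA/\mathcal B$ has at least $(t+1)^{\mu\dim\cA/\mathcal B}$ elements, so no such form exists. Choose $N\asymp\delta^q$ monomials $F_1,\dots,F_N$ of degree $\delta$ which are linearly independent on $\cA$. There are then points $y_1,\dots,y_N\in\Sigma+\dots+\Sigma$ with
\[
 \Theta=\det\big((F_i/X_0^\delta)(y_j)\big)\in k^\times.
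\]
The points $y_j$ have logarithmic height $O(t^2)$, so the product formula gives
\[
 -\log|\Theta|_p\ll N\delta t^2+N\log N.
\]

Now expand each row of $\Theta$ as a power series in $z$, with coefficients bounded by $c_0^\delta$. By multilinearity, only the choices of $N$ distinct monomials in $z$ contribute. The degrees of $N$ distinct monomials in $\rho$ variables have sum $\gg N^{1+1/\rho}$. Hence
\[
 -\log|\Theta|_p\ge c_2N^{1+1/\rho}-N\delta\log c_0
\]
with $c_2>0$. The two estimates give $\delta^{q/\rho}\ll\delta^{1+2/\mu}$. Letting $\delta\to\infty$ proves the theorem.
\end{proof}

\subsection{Localisation at a small set of primes}

Fix $n$ and write $\cG=G/G_n$. For a subset $Y$ of $\cG$, let $\cD[Y]$ be the set of elements of $\cD[\cG]$ supported on $Y$. The next lemma is a form of the uncertainty principle for finite groups (compare \cite{meshulam}).

\begin{lemma}\label{uncertainty}
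If $R$ is a left ideal of $\cD[\cG]$, then $\dim_\QQ(R\cap\cD[Y])\le\frac{\#Y}{\#\cG}\dim_\QQ R$.
\end{lemma}

\begin{proof}
Choose a total order on $\cG$. For $\sigma\in\cG$, let $d_\sigma$ be the dimension of the space of coefficients at $\sigma$ of those elements of $R$ which are supported on $\{\tau:\tau\le\sigma\}$. Then $\sum_\sigma d_\sigma=\dim R$, and $\dim(R\cap\cD[Y'])\le\sum_{\sigma\in Y'}d_\sigma$ for every subset $Y'$. Take $Y'=\tau Y$. The left side is independent of $\tau$, since $R$ is a left ideal. Averaging over $\tau\in\cG$ gives the result.
\end{proof}

\begin{definition}
For $c>0$, let $b_n(c)\in Z[\cG]$ be the sum of those primitive central idempotents $b$ of $\cD[\cG]$ for which $\dim_\QQ bP_n\ge c\dim_\QQ b\cD[\cG]$.
\end{definition}

By construction,
\begin{equation}\label{small}
 \dim_\QQ(1-b_n(c))P_n\le c\,[\cD:\QQ]\,\ell_n.
\end{equation}
For modules $R,R'$ over a simple $\QQ$-algebra $\mathcal E$, we have $\dim\Hom_{\mathcal E}(R,R')=\dim R\dim R'/\dim\mathcal E$. Hence every left ideal $R\subset b_n(c)\cD[\cG]$ satisfies
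\begin{equation}\label{large}
 \dim_\QQ\Hom_{\cD[\cG]}(R,P_n)\ge c\dim_\QQ R.
\end{equation}

\begin{proposition}\label{surject}
Let $G'\supset G_n$ be a subgroup of $G$, let $U\subset\Omega$ be non-empty and $G'$-stable, and let $e\in Z[G'/G_n]$ be an idempotent with $e\,b_n(c)=e$. Then the $\Qp$-span of the image of $eP_n$ in $eW_{n,U}$ has dimension at least
\[
 \Big(1-\frac{2g\,\nu(U)}{c}\Big)\dim eW_{n,U}.
\]
\end{proposition}

\begin{proof}
We may assume that $e\ne0$. Fix an embedding $L\subset\Cp$, inducing a prime $w_0$, and let $Y=\{y\in\cG:y^{-1}w_0\in U\}$. Then $Y$ is stable under right multiplication by $G'$, and $\#Y=\nu(U)\#\cG$. Let $G'$ act on $A^Y$ by $(\sigma x)_y=x_{y\sigma}$, and let $\cA\subset A^Y$ be the image of a non-zero integer multiple of $e$.

The map $\iota:A(L_n)\to A^Y(L_n)$, $x\mapsto(yx)_{y\in Y}$, commutes with $G'$ and with the endomorphisms of $A$. Let $\Pi\subset\cA(L_n)$ be a subgroup which spans $\iota(eP_n)$. The elements of $Y$ give exactly the embeddings of $L_n$ in $\Cp$ which induce primes in $U$. So $eW_{n,U}\otimes\Cp=\Lie\cA\otimes\Cp$, and the dimension to be estimated is that of the $\Cp$-span of $\log\Pi$.

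By \eqref{endos}, $A$ is simple over $L_n$ and $\Hom_{L_n}(\cA,A)\otimes\QQ=\cD[Y]e$, where $\sum u_yy$ acts by $x\mapsto\sum u_yx_y$. Let $\cA'$ be a quotient of $\cA$ over $L_n$. Put $E=\Hom_{L_n}(\cA',A)\otimes\QQ\subset\cD[Y]e$, so that $\dim\cA'=g\dim_\cD E\le g\dim_\QQ E$. Let $R=\cD[\cG]E$, a left ideal contained in $b_n(c)\cD[\cG]$.

For $x\in P_n$, the image of $\iota(ex)$ in $\cA'(L_n)\otimes\QQ$ vanishes if and only if $Ex=0$, that is, if and only if $Rx=0$. The map $P_n\to\Hom_{\cD[\cG]}(R,P_n)$ is surjective, as $\cD[\cG]$ is semisimple. By \eqref{large} and Lemma~\ref{uncertainty}, the image of $\Pi$ in $\cA'$ therefore has rank
\[
 \dim_\QQ\Hom_{\cD[\cG]}(R,P_n)\ge c\dim_\QQ R\ge\frac{c}{\nu(U)}\dim_\QQ E\ge\frac{c}{g\,\nu(U)}\dim\cA'.
\]
Apply Theorem~\ref{trans} with $\mu=c/(g\nu(U))$, and note that $\mu/(\mu+2)\ge1-2/\mu$.
\end{proof}

\section{The Mordell--Weil rank}\label{ranks}

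\subsection{Preliminary results on the cone}

Call $\xi\in\cC$ \emph{regular} if $\xi([\fg,X_w])\ne0$ for every $w$ with $\xi(X_w)=0$.

\begin{lemma}\label{null}
The irregular elements of $\cC$ form a compact $\Zp^\times$-stable set of measure zero.
\end{lemma}

\begin{proof}
Put $\mathfrak a_w=\Qp X_w+\Qp[\fg,X_w]$, and let $i$ be its dimension, which is independent of $w$. The set in question is the union of the annihilators $\mathfrak a_w^\perp\subset\fg^*$. The space $\mathfrak a_w$ depends only on the line $\Qp X_w$. These lines form a $G$-orbit in the projective space of $\fg\otimes\Qp$, of dimension $i-1$. So the union is the image of a compact manifold of dimension $(i-1)+(d-i)=d-1$ under an analytic map.
\end{proof}

\begin{lemma}\label{translate}
Let $\xi\in\cC$ be regular, and put $U_j=\{w\in\Omega:v_\xi(w)\ge j\}$. There are constants $\kappa,\kappa'>0$ and an integer $t\ge0$ such that the following hold for all large $j$.
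\begin{enumerate}
\item We have $\nu(U_j)\le\kappa p^{-j}$.
\item There is $\sigma\in G_j$ for which the set
\[
 \Sigma=\{w\in\Omega:v_\xi(w)=j+t+1\text{ and }v_\xi(\sigma^{-1}w)=j+t\}
\]
has measure at least $\kappa'p^{-j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $w_0$ with $\xi(X_{w_0})=0$, and consider the analytic function $\phi(\tau)=\xi(\Ad(\tau)X_{w_0})$ on $G$. We have $v_\xi(\tau w_0)=v_p(\phi(\tau))$. By regularity, $\phi$ is a submersion at each of its zeros, so near such a zero it is one of the coordinates of a chart. Haar measure has locally constant positive density in any chart. As $G$ is compact, (1) follows. For the same reason, for any neighbourhood $\mathcal N$ of $w_0$, the set of $w\in\mathcal N$ with $v_\xi(w)=i$ has measure $\gg p^{-i}$ for large $i$.

Choose $Y\in\fg$ with $\xi([Y,X_{w_0}])\ne0$, and let $t$ be the valuation of this number. Choose $\mathcal N$ such that $v_p(\xi([Y,X_w]))=t$ for all $w\in\mathcal N$. For $\sigma=\exp(p^jY)$ we have
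\[
 \xi(\Ad(\sigma^{-1})X_w)\equiv\xi(X_w)-p^j\xi([Y,X_w])\pmod{p^{2j}}.
\]
If $j>t$, then every $w\in\mathcal N$ with $v_\xi(w)=j+t+1$ therefore lies in $\Sigma$. This proves (2).
\end{proof}

\subsection{Translating the signs}

\begin{proposition}\label{key}
Let $\xi\in\cC$ be regular and let $c>0$. There is an integer $m$ such that
\[
 \lim_{n\to\infty}\tr\big(b_n(c)\,e_n(\Zp^\times\xi+p^m\fg^*)\big)=0.
\]
\end{proposition}

\begin{proof}
We use the notation of Lemma~\ref{translate}. Choose $j>t+1$ large enough for that lemma to hold and for
\begin{equation}\label{choice}
 a\kappa'p^{-j}>\Big(2g\kappa+\frac{4g^2\kappa^2}{c}\Big)p^{-2j}.
\end{equation}
Put $m=2j$, $U=U_j$ and $G'=G_{\xi,m}$. Let $e_n$ be as in \eqref{pattern}, and put $f_n=b_n(c)e_n$. Suppose that the proposition fails for this $m$. Then there is $\delta\in\{\pm1\}$ such that $\tr(f_n)$ is bounded away from zero for infinitely many $n$ with $(-1)^n=\delta$. For the rest of the proof, $n$ runs over these integers.

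Let $s$ be given by \eqref{pattern}, and put $\bJ=\pi_U\bK^s$. Both $s$ and $U$ are stable under $G'$, so $\bJ$ is a $Z\otimes\Lambda(G')$-submodule of $\bN_U^s$.

\medskip
\emph{Step 1: $\bJ$ is almost all of $\bN^s_U$.} Let $\chi$ be a character occurring in $e_n$, with idempotent $e_\chi$. Its stabiliser is $G'$, so $e_\chi\tau e_\chi=0$ for $\tau\notin G'$. As $b_n(c)$ is central, $b_n(c)e_\chi=e_\chi b_n(c)e_\chi$ is supported on $G'/G_n$. Hence $f_n$ is an idempotent of $Z[G'/G_n]$.

Let $Q_n\subset M_n\cap e_nW_n$ be the $\Qp$-span of the image of $f_nP_n$. By Lemmas~\ref{images}(2) and~\ref{match}(2), the subspace $Q_n\cap\bK^s[n]$ has negligible codimension in $Q_n$. It is fixed by $f_n$, and $f_n$ commutes with $\pi_U$. So $\pi_U$ maps it into $f_n\bJ[n]$. By Proposition~\ref{surject} and \eqref{dimW},
\[
 \dim f_n\bJ[n]\ge\Big(1-\frac{2g\,\nu(U)}c\Big)g\,\nu(U)\tr(f_n)\ell_n-o(\ell_n).
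\]
By Lemma~\ref{images}(1), the left side is $r(\bJ)\tr(f_n)\ell_n+o(\ell_n)$. Since $\tr(f_n)$ is bounded away from zero, we obtain $r(\bJ)\ge g\nu(U)-2g^2\nu(U)^2/c$. Now $r(\bN^s_U)=g\nu(U)+g\nu(U_m)$ by \eqref{signedranks}, so
\begin{equation}\label{step1}
 r(\bN_U^s/\bJ)\le g\,\nu(U_m)+\frac{2g^2}c\nu(U)^2.
\end{equation}

\medskip
\emph{Step 2: reciprocity.} Let $\sigma\in G_j$ be as in Lemma~\ref{translate}(2). Since $\Ad(\sigma)\equiv1\pmod{p^j}$, we have $\sigma U=U$, and $\sigma s=s$ outside $U$. The space $e_n(\bK^s+\sigma\bK^s)[n]$ lies in $M_n$. By Lemma~\ref{match}(1), its components outside $U$ lie in $W_n$. Both $M_n$ and $W_n$ are isotropic, so its projection $e_n(\bJ+\sigma\bJ)[n]$ to $N_{n,U}$ is isotropic.

The idempotent $e_n$ is invariant under inversion. So the pairing is perfect on $e_nN_{n,U}$, and $e_nW_{n,U}$ is its own annihilator there. Hence $\dim e_n(\bJ+\sigma\bJ)[n]\le\dim e_nW_{n,U}$. As $\tr(e_n)$ is a positive constant, \eqref{dimW} and Lemma~\ref{images}(1) for the group $G_m$ give
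\begin{equation}\label{step2}
 r(\bJ+\sigma\bJ)\le g\,\nu(U).
\end{equation}

\medskip
\emph{Step 3: the contradiction.} The set $\Sigma$ is contained in $U$. Since $j+t+1<m$, the functions $s$ and $\sigma s$ take opposite non-zero values on $\Sigma$. So \eqref{signedranks} gives
\[
 r(\bN_U^s+\sigma\bN_U^s)\ge g\,\nu(U)+a\,\nu(\Sigma).
\]
Translation by $\sigma$ preserves ranks, so the left side is at most $r(\bJ+\sigma\bJ)+2r(\bN^s_U/\bJ)$. By \eqref{step1} and \eqref{step2},
\[
 a\,\nu(\Sigma)\le2g\,\nu(U_m)+\frac{4g^2}c\nu(U)^2.
\]
In view of Lemma~\ref{translate}, this contradicts \eqref{choice}.
\end{proof}

We can now prove the general theorem. Here $A$ need not be simple.

\begin{theorem}\label{main}
Suppose that $L$ and $A$ satisfy Assumptions~\ref{assL} and~\ref{assA}. For every sector $\cU$ contained in the cone $\cC$,
\[
 \dim_\QQ e_n(\cU)\big(A(L_n)\otimes\QQ\big)=o([L_n:\QQ]).
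\]
In particular, if $\cC=\fg^*$, then $\rank A(L_n)=o([L_n:\QQ])$.
\end{theorem}

\begin{proof}
We may assume that $A$ is simple. Let $c,\varepsilon>0$. By Lemma~\ref{null}, the irregular elements of $\cC$ lie in a sector $\cU_0$ of volume less than $\varepsilon$. The compact set $\cU\setminus\cU_0$ is covered by finitely many of the sectors provided by Proposition~\ref{key}. The function $\cU'\mapsto\tr(b_n(c)e_n(\cU'))$ on sectors is additive, non-negative and bounded by $\vol(\cU')$. Hence $\limsup_n\tr(b_n(c)e_n(\cU))\le\varepsilon$. As $\varepsilon$ is arbitrary, this trace tends to zero.

Since $P_n\otimes\Qp\subset H_n$, Lemma~\ref{regular} and \eqref{descent} give
\[
 \dim_\QQ b_n(c)e_n(\cU)P_n\le r(\bH)\tr\big(b_n(c)e_n(\cU)\big)\ell_n+o(\ell_n)=o(\ell_n).
\]
With \eqref{small}, we obtain $\limsup_n\dim_\QQ(e_n(\cU)P_n)/\ell_n\le c[\cD:\QQ]$. Let $c\to0$. The last assertion is the case $\cU=\fg^*$, for which $e_n(\cU)=1$.
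\end{proof}

\section{Isogeny towers}\label{towers}

In this section $p\ge5$, and $B$ is a principally polarised abelian variety over $\QQ$ of dimension $h\ge1$. We assume that $B$ has good reduction at $p$ with Frobenius polynomial $(X^2+p)^h$, and that $\Gal(\QQ(B[p])/\QQ)=\mathrm{GSp}_{2h}(\FF_p)$.

By Serre's lemma \cite{serre}, no proper closed subgroup of $\mathrm{Sp}_{2h}(\Zp)$ surjects onto $\mathrm{Sp}_{2h}(\FF_p)$. As the multiplier is the cyclotomic character, $\Gal(\QQ(B[p^\infty])/\QQ)=\mathrm{GSp}_{2h}(\Zp)$. Let $L$ be the fixed field of the scalars, and let $K_n\subset\QQ(B[p^n])$ be the fixed field of the scalars at level $n$. We take $G_0=\Gal(L/K_1)$, so that $L_n=K_{n+1}$ and $\fg=p\,\mathfrak{sp}_{2h}(\Zp)$. We identify $\fg^*$ with $\mathfrak{sp}_{2h}(\Zp)$ by the pairing $p^{-1}\Tr(\xi Y)$.

\begin{remark}
Such varieties with $h=2$ exist for every $p\ge5$. Lift the square of a supersingular elliptic curve over $\FF_p$ to a principally polarised abelian surface over $\Zp$ whose generic fibre is the Jacobian of a curve $y^2=f(x)$. All rational sextics which are $p$-adically close enough to $f$ give Jacobians with good reduction and the same Frobenius polynomial. By Hilbert's irreducibility theorem, almost all of these have surjective mod $p$ representation.
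\end{remark}

\subsection{The cone}

Fix a non-square $\Delta\in\Zp^\times$, and put $\mathcal J=\{J\in\mathfrak{sp}_{2h}(\Zp):J^2=\Delta\}$.

\begin{lemma}\label{check}
The extension $L$ satisfies Assumption~\ref{assL}, and
\[
 \cC=\{\xi\in\mathfrak{sp}_{2h}(\Zp):\Tr(\xi J)=0\text{ for some }J\in\mathcal J\}.
\]
\end{lemma}

\begin{proof}
As in the proof of Proposition~\ref{local}, we have $V_pB\cong V_0^h$ locally at $p$. An element of the local Galois group acts on $V_0$ by a scalar in $\Qp$ if and only if it fixes $\Qq$ and its image under $\psi$ lies in $\Zp^\times$. By Lubin--Tate theory, $L_w=\Qrc$.

The character $\psi$ maps inertia onto the units of $\Qq$. So $\sqrt\Delta$ acts on $T_pB$ as a similitude $J$ with multiplier $-\Delta$ and square $\Delta$. Hence $J\in\mathcal J$, and $X_w$ is a non-zero multiple of $J$. Each element of $\mathcal J$ makes $T_pB$ into a unimodular hermitian lattice of rank $h$ over the integers of $\Qq$, and all such lattices are isometric. So $\mathcal J$ is a single orbit under $\mathrm{Sp}_{2h}(\Zp)$, which gives the description of $\cC$.

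The element $J$ is not central modulo $p$. So the closed normal subgroup of $\mathrm{GSp}_{2h}(\Zp)$ generated by inertia contains $\mathrm{Sp}_{2h}(\FF_p)$ modulo $p$. By Serre's lemma, applied to its commutator subgroup, it contains $\mathrm{Sp}_{2h}(\Zp)$. Its multiplier is surjective, so it is the whole group. This proves (2). Finally, a finite normal subgroup of an open subgroup of $G$ has open centraliser, so it acts trivially on $\fg$. The adjoint action of $G$ is faithful, which proves (3).
\end{proof}

\begin{lemma}\label{cone}
If $h\ge2$, then $\cC=\fg^*$. If $h=1$, then $\cC$ contains every $\xi$ which is not nilpotent modulo $p$.
\end{lemma}

\begin{proof}
On $\mathfrak{sl}_2(\Zp)$, the form $(Y,Y')=\frac12\Tr(YY')$ is unimodular and $Y^2=(Y,Y)$. Let $\xi\in\mathfrak{sl}_2(\Zp)$ be non-zero modulo $p$, and let $t\in\Zp$ be such that $t^2-\Delta(\xi,\xi)$ is a unit. We claim that there is $J\in\mathfrak{sl}_2(\Zp)$ with $J^2=\Delta$ and $(J,\xi)=t$.

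If $(\xi,\xi)$ is a unit, then $\xi^\perp$ is a unimodular plane, so it represents every unit. Take $J=t\xi/(\xi,\xi)+J'$, where $J'\in\xi^\perp$ satisfies $(J',J')=\Delta-t^2/(\xi,\xi)$. If $p$ divides $(\xi,\xi)$, then $t$ is a unit. Choose $Y$ with $(Y,\xi)=1$, and put $J=(t-x(\xi,\xi))Y+x\xi$ for $x\in\Zp$. Then $(J,\xi)=t$, and $(J,J)\equiv t^2(Y,Y)+2tx\pmod p$ as a polynomial in $x$. By Hensel's lemma we may choose $x$ with $(J,J)=\Delta$. This proves the claim, and the case $t=0$ gives the assertion for $h=1$.

Let $h\ge2$ and $\xi\in\mathfrak{sp}_{2h}(\Zp)$. We may assume that $\xi$ is non-zero modulo $p$, so the quadratic form $\langle x,\xi x\rangle$ on $B[p]$ is non-zero. Choose $x_1$ on which it does not vanish, and a plane containing $x_1$ which is isotropic for the Weil pairing. The form vanishes on at most two lines of this plane, so the plane has a basis $x_1,x_2$ on which it does not vanish.

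Extend $x_1,x_2$ to a symplectic basis and lift it. This writes $T_pB$ as an orthogonal sum of $h$ symplectic planes, in such a way that the diagonal blocks $\xi_1,\xi_2\in\mathfrak{sl}_2(\Zp)$ of $\xi$ are non-zero modulo $p$. For $J=J_1\oplus\dots\oplus J_h\in\mathcal J$ we have $\Tr(\xi J)=2\sum_i(\xi_i,J_i)$. Fix $J_i$ for $i\ge3$. By the claim, each of $(\xi_1,J_1)$ and $(\xi_2,J_2)$ can be given any value outside at most two residue classes modulo $p$. Since $p\ge5$, we can make the sum zero.
\end{proof}

\begin{theorem}\label{isogeny}
Let $A$ be an abelian variety satisfying Assumption~\ref{assA}.
\begin{enumerate}
\item If $h\ge2$, then $\rank A(K_n)=o([K_n:\QQ])$.
\item If $h=1$, let $\cU$ be the sector of elements which are not nilpotent modulo $p$. Then $e_n(\cU)(A(L_n)\otimes\QQ)$ has dimension $o(p^{3n})$.
\end{enumerate}
\end{theorem}

\begin{proof}
Combine Theorem~\ref{main} with Lemmas~\ref{check} and~\ref{cone}.
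\end{proof}

In (2), the idempotent $e_n(\cU)$ cuts out a proportion $1-1/p$ of the regular representation of $\mathrm{PGL}_2(\ZZ/p^{n+1})$.

\subsection{Tate--Shafarevich groups}

\begin{lemma}\label{norm}
Let $A$ satisfy Assumption~\ref{assA}. Then $\dim_{\FF_p}H^1\big(L_{n+1,w}/L_{n,w},A(L_{n+1,w})\big)\gg p^n$ for large $n$.
\end{lemma}

\begin{proof}
Write $K=L_{n,w}$ and $K'=L_{n+1,w}$. For large $n$, the extension $K'/K$ is cyclic and totally ramified of degree $p$. By Tate duality, the group in question is dual to the cokernel of the norm $A^\vee(K')\to A^\vee(K)$.

The valuation of the different of $K'/K$ tends to $1$ \cite[\S3.1]{tate}. So for large $n$ we have $v_p(\tau x-x)\ge1/p$ for all $\tau\in\Gal(K'/K)$ and $x\in\cO_{K'}$. Let $R\subset R'$ be the quotients of $\cO_K$ and $\cO_{K'}$ by the elements of valuation at least $1/p$. Then $\Gal(K'/K)$ acts trivially on $R'$, and the $p$-th power of any element of $R'$ is a norm, so lies in $R$.

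Let $\tilde A$ be the reduction of $A^\vee$, with Frobenius $\mathrm{Fr}$ and Verschiebung $\mathrm{Ver}$. The norm induces $p=\mathrm{Ver}\circ\mathrm{Fr}$ on $\tilde A(R')$, and $\mathrm{Fr}$ maps $\tilde A(R')$ into $\tilde A(R)$. So the cokernel of the norm surjects onto the cokernel of $\mathrm{Ver}$ on the finite group $\tilde A(R)$, which has the same order as the kernel. As $\tilde A$ is not ordinary, the differential of $\mathrm{Ver}$ has a non-zero kernel $\mathfrak k$. Let $I\subset R$ be the ideal of elements of valuation at least $1/(2p)$. It has square zero, so the kernel of $\mathrm{Ver}$ contains $\mathfrak k\otimes I$. Finally, $\dim_{\FF_p}I\gg p^n$.
\end{proof}

\begin{theorem}\label{sha}
If $h\ge2$ and $A$ satisfies Assumption~\ref{assA}, then $\dim_{\FF_p}\Sha(A/K_n)[p]\gg[K_n:\QQ]$ for large $n$.
\end{theorem}

\begin{proof}
Let $\mathcal S_n\subset H^1(L_n,A[p])$ consist of the classes which lie in the Kummer image at all places not above $p$, and which enter the Kummer image over $L_{n+1}$ at the places above $p$. Consider the Greenberg--Wiles formula for the difference between the dimensions of a Selmer group and its dual. For the Kummer conditions this difference is at most $2g$ in absolute value, where $g=\dim A$. Enlarging the condition at a prime above $p$ increases it by the dimension in Lemma~\ref{norm}, and $L_n$ has $\gg\ell_n/p^n$ such primes. Hence $\dim\mathcal S_n\gg\ell_n$.

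Restriction maps $\mathcal S_n$ to the $p$-Selmer group of $A$ over $L_{n+1}$. Its kernel lies in $H^1(G_n/G_{n+1},A(L_{n+1})[p])$, which has bounded order. By Theorem~\ref{isogeny}, the subgroup $A(L_{n+1})/p$ of the $p$-Selmer group has negligible dimension. The quotient is $\Sha(A/L_{n+1})[p]$.
\end{proof}

\begin{corollary}
Suppose that $h\ge2$, and let $F$ be a number field in which $p$ splits completely. Let $E$ be an elliptic curve over $F$ with good reduction at all primes above $p$, and supersingular reduction at one or more of them. Then
\[
 \rank E(FK_n)=o([K_n:\QQ])\qquad\text{and}\qquad\dim_{\FF_p}\Sha(E/FK_n)[p]\gg[K_n:\QQ]
\]
as $n\to\infty$. The same holds with $B$ in place of $E$.
\end{corollary}

\begin{proof}
By Assumption~\ref{assL}(2), the fields $F$ and $L$ are linearly disjoint. So it is enough to check Assumption~\ref{assA} for the Weil restriction $A$ of $E$ to $\QQ$. Its Frobenius polynomial at $p$ is the product of those of $E$ at the primes above $p$. As $p\ge5$, each of these is ordinary or equal to $X^2+p$. Every simple factor of $A$ admits a non-zero homomorphism to $E$ over $F$, so it is not ordinary at $p$. For $B$, the Weil restriction of $B_F$ has Frobenius polynomial $(X^2+p)^{h[F:\QQ]}$.
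\end{proof}

\section{Difficulties}\label{difficulties}

The proof of Proposition~\ref{key} needs signs which can be moved. If $L$ contains the cyclotomic $\Zp$-extension, then the derivative of the cyclotomic character gives an element of $\fg^*$ which vanishes at no $X_w$. Near this element the sign is constant on $\Omega$, so the signed Selmer group is $G$-stable and translation gives no information. Theorem~\ref{main} therefore never treats the whole Mordell--Weil group over such an extension.

It can still treat most of it. Suppose that $L$ satisfies Assumption~\ref{assL}, that $G=\mathrm{GL}_2(\Zp)/\mu_{p-1}$, and that $X_w$ is a multiple of $\mathrm{diag}(1,0)$. A matrix which is not scalar modulo $p$ is conjugate to a companion matrix, whose upper left entry is zero. So $\cC$ contains a sector of volume $1-p^{-3}$. The same obstruction of constant signs accounts for the nilpotent parameters omitted from Theorem~\ref{isogeny}(2). The full division tower $\QQ(B[p^\infty])$ has two-dimensional decomposition groups, and lies outside Assumption~\ref{assL} altogether.

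There are two further limitations. Theorem~\ref{trans} applies to algebraic points and not to Selmer classes, so we do not bound the corank of $\Sha(A/L_n)[p^\infty]$. Moreover, the error term in \eqref{harris} saves a factor $p^n$ for each fixed module, but the proof uses infinitely many modules $\bK^s$, and we have no uniformity in $s$. For this reason we obtain $o([L_n:\QQ])$ and not Harris's bound $O(p^{-n}[L_n:\QQ])$.

\end{document}
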